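\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\def\Ind{\operatorname{Ind}}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}
\def\ev{\operatorname{ev}}
\def\Spin{\operatorname{Spin}}
\def\Sp{\operatorname{Sp}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\SU{\operatorname{SU}}
\def\U{\operatorname{U}}
\newcommand{\fr}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}

\begin{document}

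\title[Restriction to minimal parabolic subgroups]{Restriction of irreducible unitary representations of real reductive groups to minimal parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real reductive group with maximal compact subgroup $K$ and minimal parabolic subgroup $P=MAN$. We determine the restriction to $MN$ of every irreducible unitary representation of $G$: each multiplicity is a limit of multiplicities of $K$-types. If $-1$ lies in the restricted Weyl group, for instance if $G$ has discrete series or is simple of real rank one, the same formula gives the restriction to $P$, which is then a direct sum of irreducible representations. This extends the branching laws of Liu, Oshima and Yu for $\Spin(N,1)$, and answers in general a question that goes back to Vogan. The main tools are Kostant's cascade, Mackey theory, a Casimir estimate, and the Stone--von Neumann theorem in a semiclassical limit.
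\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

The branching problem asks how an irreducible unitary representation of a Lie group decomposes on a closed subgroup. For reductive subgroups there is an extensive theory, developed in the discretely decomposable case by Kobayashi \cite{Ko} and many others. For parabolic subgroups much less is known, although Mackey's method and the orbit method say which representations to expect. The difficulty is to find the multiplicities.

Let $G$ be a real reductive group, $K$ a maximal compact subgroup and $P=MAN$ a minimal parabolic subgroup. Liu, Oshima and Yu \cite{LOY} computed $\pi|_P$ for every irreducible unitary representation $\pi$ of $\Spin(N,1)$, going through the classification of the unitary dual. In their Appendix C, prompted by a question of Vogan, they note that $MN$ is a limit of conjugates of $K$, and they check on their formulas that $\pi|_{MN}$ can be read off from the $K$-types. The question makes sense for every $G$.

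\begin{question}\label{Q:main}
Let $\pi$ be an irreducible unitary representation of $G$. Is $\pi|_{MN}$ determined by $\pi|_K$, and by what formula?
\end{question}

We answer it for all $G$ and all $\pi$. To state the result, suppose that $G$ is connected. Let $\cB$ be Kostant's cascade of strongly orthogonal restricted roots. To each initial subset $S=\{\gamma_1,\dots,\gamma_r\}$ of $\cB$ belongs a finite set $\mathcal F_S$ of functionals on $\fr n$. Each $f\in\mathcal F_S$ determines a subgroup $A_f\subset A$, a compact group $K_f\subset K$, and weights $\gamma_1^c,\dots,\gamma_r^c$ of $K$, the Cayley transforms of the $\gamma_j$. Each $\kappa\in\widehat{K_f}$ determines induced representations $I_P(f,\kappa)$ and $I_{MN}(f,\kappa)$, and a weight $\mu$ of $K$ modulo the $\gamma_j^c$. The definitions are in \S\ref{SS:repP} and \S\ref{SS:connected}. Write $V_\mu$ for the $K$-type of highest weight $\mu$, and put
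\begin{equation}\label{Eq:limit}
m_\pi(f,\kappa)=\lim_{k_r\to\infty}\cdots\lim_{k_1\to\infty}
\bigl[\pi|_K:V_{\mu+k_1\gamma_1^c+\dots+k_r\gamma_r^c}\bigr].
\end{equation}

\begin{theorem}\label{T:intro}
Let $\pi$ be an irreducible unitary representation of $G$. The limits \eqref{Eq:limit} exist in $\{0,1,\dots,\infty\}$, and there is a largest initial set $S$ for which they do not all vanish. For this $S$,
\[
\pi|_{MN}\cong\bigoplus_{f\in\mathcal F_S}\ \bigoplus_{\kappa\in\widehat{K_f}}
m_\pi(f,\kappa)\int^\oplus_{A/A_f}I_{MN}(f,\kappa)^a\,da .
\]
If $-1$ lies in the Weyl group of $\fr a$, then
\[
\pi|_P\cong\bigoplus_{f\in\mathcal F_S}\ \bigoplus_{\kappa\in\widehat{K_f}}m_\pi(f,\kappa)\,I_P(f,\kappa).
\]
In each formula, the representations that occur are irreducible and pairwise inequivalent.
\end{theorem}

The second formula applies to every simple group whose restricted root system is not $A_n$ ($n\ge2$), $D_{2n+1}$ or $E_6$, and to every group with discrete series. No admissibility is assumed, and the classification of the unitary dual is not used. The formulas are as explicit as the $K$-types, which are given by Blattner's formula for discrete series \cite{HS} and by an algorithm in general \cite{V2}.

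The main step of the proof concerns a single root. Let $\beta$ be the highest restricted root and $G'$ the centralizer of a corresponding $\fr{sl}_2$-triple. Mackey theory attaches to any unitary representation $\cH$ of $G$ a unitary representation $\cH'$ of a cover of $G'$. We show that the $(K\cap G')$-multiplicities of $\cH'$ are the stable $K$-multiplicities of $\cH$ in the direction $\beta^c$ (Theorem~\ref{T:step}). The convergence of conjugates of $K$ is not enough for this, because spectral multiplicity is unstable under limits. We therefore construct vectors on each side which concentrate at a distant point of the minimal real nilpotent orbit. Near that point $G$ acts like a Heisenberg group. Both the highest weight condition for $K$ and the vacuum condition for $N$ become annihilation equations, and the two systems differ only by central elements. Since Theorem~\ref{T:step} holds for all unitary representations, it can be iterated along the cascade.

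We now mention earlier work. Restrictions to a minimal parabolic subgroup were known for holomorphic discrete series (Rossi--Vergne \cite{RV}), for groups of small dimension (Martin \cite{Ma}, Fabec \cite{Fa}, and Liu \cite{Li} for discrete series of $\SU(2,1)$), and for $\Spin(N,1)$ \cite{LOY}. For $\GL_n$ one has Kirillov's conjecture on the mirabolic subgroup, proved by Sahi \cite{Sa} for tempered representations and by Baruch \cite{Ba} in general; see \cite{Zh} for the related moment maps. Dooley and Ricci \cite{DR} studied the contraction of $K$ to $MN$ in real rank one. That multiplicities increase in the direction $\beta^c$ is the phenomenon of Vogan's pencils \cite{V1}. The uniqueness of $S$ (Proposition~\ref{P:pure}) is a form of the purity of rank, due to Howe \cite{Ho} and extended by Li \cite{JLi} and Salmasian \cite{Sal}. We prove it in the generality we need, using Howe's idea of enlarging the group that preserves a spectral subspace, and invariants of the type introduced by Lipsman and Wolf \cite{LW}. The use of vectors localized at a point of $\g^*$ follows Nelson and Venkatesh \cite{NV}.

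The method has a natural limit. For the three excluded types of root system, we describe $\pi|_P$ only up to the action of $A_f$ on a multiplicity space. This action cannot be recovered from $K$-types, already for $\SL_3(\bbR)$ (Remark~\ref{R:SL3}).

In Section~\ref{S:prelim} we fix notation and construct the relevant representations of $P$ and $MN$. Section~\ref{S:N} treats the restriction to $N$. Section~\ref{S:step} contains the comparison with $K$-types. In Section~\ref{S:laws} we deduce the branching laws and give examples.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation and conventions}\label{SS:notation}

{\it Reductive groups.} Let $G$ be a Lie group with finitely many components and reductive Lie algebra $\g$, whose connected subgroup with Lie algebra $[\g,\g]$ has finite center. We assume given a Cartan decomposition $G=K\exp\fr s$ with $K$ compact, the corresponding involution $\theta$ of $\g$, and a $G$-invariant symmetric form $B$ such that $-B(\cdot,\theta\cdot)$ is an inner product. Fix a maximal abelian subspace $\fr a\subset\fr s$ and positive roots in the restricted root system $\Sigma$. Let $w_0$ be the longest element of the Weyl group, $M=Z_K(\fr a)$ and $P=MAN$. We assume that $M$ meets every component of $G$. These hypotheses hold in the Harish-Chandra class and pass to finite central extensions.

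\smallskip
{\it Representations.} Unitary representations are on separable Hilbert spaces, except in \S\ref{SS:KtoQ}, where we take an ultrapower. Induction is unitary. The multiplicity of an irreducible representation $\kappa$ of a compact group in $V$ is $[V:\kappa]\in\{0,1,\dots,\infty\}$. For $R\in\g_\bbC$ and a smooth vector $v$ we write $Rv$ for $d\pi(R)v$.

\smallskip
{\it The cascade.} Call the highest roots of the irreducible components of $\Sigma$ the \emph{top roots}. The cascade $\cB$ consists of the top roots and, recursively, the cascade of the system of roots orthogonal to them (cf.\ \cite{Kos}). Its elements are strongly orthogonal, and $w_0$ is the product of the reflections in them. Each $\gamma\in\cB$ is the highest root of an irreducible subsystem spanned by a set $\Pi_\gamma$ of simple roots. The root spaces of this subsystem generate a connected simple subgroup $G(\gamma)$, which is normal in $G$ if $\gamma$ is a top root.

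The sets $\Pi_\gamma$ are nested or disjoint. Write $\delta\le\gamma$ if $\Pi_\gamma\subset\Pi_\delta$. If $\delta<\gamma$, then $\Pi_\gamma$ is orthogonal to $\delta$. A subset $S\subset\cB$ is \emph{initial} if $\gamma\in S$ and $\delta\le\gamma$ imply $\delta\in S$. We always number $S=\{\gamma_1,\dots,\gamma_r\}$ so that smaller elements come first.

A vector $X\in\g_\gamma$ is \emph{normalized} if $X$, $Y=-\theta X$ and $H_\gamma=[X,Y]$ form an $\fr{sl}_2$-triple. The normalized vectors form a sphere. For such $X$ put $\chi=B(Y,\cdot)/B(Y,X)$.

\subsection{The parabolic subgroup attached to a top root}\label{SS:top}

Fix a top root $\beta$ and a normalized $X\in\g_\beta$. Put $H=H_\beta$, and scale $B$ so that $B(X,Y)=1$. Let $\g_j$ be the $j$-eigenspace of $\ad H$. Then $|j|\le2$ and $\g_2=\g_\beta$. Put
\[
d=\dim\g_2,\qquad \fr u=\g_1+\g_2,\qquad U=\exp\fr u,\qquad L=Z_G(H),\qquad Q=LU .
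\]
Let $G'$ be the centralizer of the triple and $K'=K\cap G'$. Define
\begin{gather*}
JR=\theta[Y,R]\quad(R\in\fr u),\qquad \g_1^+=\{W\in\g_{1,\bbC}:\bi JW=W\},\\
\fr b=J\g_2,\qquad \fr w=\g_2+\g_1+\fr b,\qquad \fr z=\g'+\g_{-1}+\g_{-2}.
\end{gather*}
We also need the Cayley transform of the triple,
\[
h=-\bi(X-Y)\in\bi\fr k,\qquad E_\pm=\tfrac12\bigl(H\pm\bi(X+Y)\bigr)\in\fr s_\bbC .
\]
It satisfies $[h,E_\pm]=\pm2E_\pm$ and $[E_+,E_-]=h$, and $E_+^*=-E_-$ in any unitary representation. Let $\fr k(j)$ be the $j$-eigenspace of $\ad h$ in $\fr k_\bbC$, and put $\fr v=\fr k(1)+\fr k(2)$. Note that $E_+$ commutes with $\fr v$ and with $K'$.

\begin{lemma}\label{L:structure}
\begin{enumerate}
\item We have $JX=H$, $J(\g_2\cap\ker\chi)\subset\fr m$ and $\g=\fr w\oplus\fr z$. The radical of the form $\chi([\cdot,\cdot])$ is $\fr z$. The map $J$ extends to a $K'$-invariant complex structure on $\fr w$, and $(R,R')=-\chi([R,JR'])$ is an inner product on $\fr w$.
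\item We have $\fr k(0)=\fr k'_\bbC\oplus\bbC h$. The space $\fr v$ is spanned by the elements
\[
W+\theta W\quad(W\in\g_1^+),\qquad R+\bi JR+\theta R\quad(R\in\g_2\cap\ker\chi).
\]
Moreover $2\bi(E_++h)=X+\bi JX-3Y$.
\item If $d>1$, then $M$ is transitive on the normalized vectors of $\g_\beta$. The group $G'$ satisfies the hypotheses of \S\ref{SS:notation}. It has minimal parabolic subgroup $P\cap G'$ and cascade $\cB\setminus\{\beta\}$, and $L=MAG'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $R\in\g_2\cap\ker\chi$, the element $[Y,R]$ of $\fr m+\fr a$ is orthogonal to $\fr a$, so it lies in $\fr m$. Since $JR=-[X,\theta R]$, we have $\fr w=[X,\g]$. This is a complement to $\fr z$, the centralizer of $Y$. On $\g_1$ we have $J^2W=-[X,[Y,W]]=-W$, and on $\fr b$ we define $J$ by $J^2=-1$. Finally $(R,R')=-B([Y,R],\theta[Y,R'])$ on $\fr u$, and $\g_2$ and $\fr b$ are isotropic.

(2) Under the triple, $\g$ is the sum of $\g'$, the two-dimensional modules generated by $\g_1$, and the three-dimensional modules generated by $\g_2$. For $W\in\g_{1,\bbC}$, the vector $W+\bi[Y,W]=W+\bi\theta JW$ has $h$-eigenvalue $1$, and it is fixed by $\theta$ exactly when $W\in\g_1^+$. For $R\in\g_2\cap\ker\chi$, let $\phi\colon\fr{sl}_2\to\g$ be the module map with $\phi(X)=R$. Then $\phi(H)=-JR\in\fr k$, so $\theta\phi=-\phi\theta$. Hence $\phi(h)\in\fr s_\bbC$, while $\phi(E_+)=\frac{\bi}2(R+\bi JR+\theta R)$ lies in $\fr k_\bbC$. The last identity is immediate.

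(3) For $R\in\g_2\cap\ker\chi$ we have $[X,JR]=2R$. So the $M$-orbit of $X$ is open in the sphere. The root spaces orthogonal to $\beta$ lie in $\g'$, and $\g_0=\g'\oplus\fr b$, so they are the root spaces of $\g'$. An element of $K'$ (or of $K\cap L$) can be multiplied by an element of the identity component of that group so as to normalize $\fr a$ and the positive roots. It then lies in $M$. The assertions follow.
\end{proof}

Let $(\pi,\cH)$ be a unitary representation of $G$. We recall three standard facts. First, a vector fixed by $\exp\g_2$ is fixed by $G(\beta)$ \cite{HM}. Second, the complement of $0$ in $\g_2^*$ consists of one or two open $L$-orbits. By Mackey's theorem \cite{Mac}, the spectral subspace of $\exp\g_2$ for the orbit of $\chi$ is, as a representation of $Q$,
\begin{equation}\label{Eq:Mackey}
\Ind_{G'U}^Q\cH_\chi,\qquad \cH_\chi=\omega_\chi\otimes\cH' .
\end{equation}
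Here $\omega_\chi$ is the irreducible representation of $U$ on which $\exp\g_2$ acts by $e^{\bi\chi}$, extended by the Weil representation to a double cover $\tilde G'$ of $G'$, and $\cH'$ is a unitary representation of $\tilde G'$. Third, $\g_1^+$ annihilates a unique line $\Omega\subset\omega_\chi$, the \emph{vacuum} \cite{Fo}. The group $\tilde K'$ acts on it by a character, also written $\Omega$. The orthogonal projection onto it is a constant multiple of
\begin{equation}\label{Eq:vacuum}
\int_{\g_1}e^{-|W|^2/4}\,\omega_\chi(\exp W)\,dW .
\end{equation}
Note that $\Omega\otimes\cH'$ is a representation of $K'$ itself.

The component of a smooth vector in \eqref{Eq:Mackey} is a smooth function on $Q$ \cite{Po}. Evaluation at the identity gives a $K'U$-map
\[
\ev\colon\cH^\infty\to\cH_\chi .
\]
Its image is dense, because $\cH^\infty$ is dense and $Q$-invariant. For $u\in\cH^\infty$, the spectral measure of $u$ under $\exp\g_2$ has a smooth density near $\chi$. We normalize $\ev$ so that the value of this density at $\chi$ is $\|\ev u\|^2$.

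\subsection{Irreducible unitary representations of $P$ and $MN$}\label{SS:repP}

A \emph{cascade functional} with support $S$ is a sum $f=\sum_{\gamma\in S}B(Y_\gamma,\cdot)$, where $S$ is initial and $0\ne Y_\gamma\in\g_{-\gamma}$. It is $A$-conjugate to a unique \emph{normalized} one, $f=\chi_1+\dots+\chi_r$, given by normalized vectors $X_j\in\g_{\gamma_j}$. By Lemma~\ref{L:structure}(3) and induction, the normalized functionals with support $S$ form finitely many $M$-orbits. Let $\mathcal F_S$ be a set of representatives.

Let $f$ be normalized. Let $G_f$ be the centralizer of the $r$ commuting triples, and let $K_f$, $M_f$, $A_f$ be its intersections with $K$, $M$, $A$. Let $Q_S=L_SU_S$ be the standard parabolic subgroup with $L_S=Z_G(H_{\gamma_1},\dots,H_{\gamma_r})$. Then
\begin{equation}\label{Eq:QS}
Q_S=PG_f,\qquad P\cap G_fU_S=M_fA_fN .
\end{equation}

Apply \eqref{Eq:Mackey} to $\gamma_1$, then to the top root $\gamma_2$ of $\tilde G'$, and so on. We obtain a finite cover $\tilde G_f$ of $G_f$, a representation $\omega_f=\omega_{\chi_1}\otimes\dots\otimes\omega_{\chi_r}$ of $\tilde G_f\ltimes U_S$ which is irreducible on $U_S$, and a unitary representation $\cH_f$ of $\tilde G_f$. By induction in stages,
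\begin{equation}\label{Eq:tower}
\Ind_{G_fU_S}^{Q_S}(\omega_f\otimes\cH_f)
\end{equation}
is the spectral subspace of $\pi|_{U_S}$ for the $L_S$-orbit of $\omega_f$. In particular $\cH_f$ does not depend on the numbering of $S$.

On $N=(N\cap G_f)U_S$, the representation $\omega_f$ is the one attached by Kirillov to $f|_{\fr n}$. To see this, choose at each step a Lagrangian in $\g_1$ stable under $N\cap G'$. The resulting Schr\"odinger models exhibit $\omega_f$ as induced from a polarization at $f$. We use the notation $\omega_f$ for this representation of $N$ also when $f$ is not normalized.

For an initial set $S'$, the restriction $\omega_f|_{U_{S'}}$ is a multiple of $\omega_{f'}$, where $f'$ is the part of $f$ supported on $S\cap S'$. Distinct cascade functionals with support in $S'$ give inequivalent representations of $U_{S'}$: read off the central character on $\g_\beta$, cancel the corresponding tensor factor, and repeat.

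The tensor product $\Omega_f$ of the vacuum lines is a character of $\tilde K_f$. Twisting $\omega_f$ by $\Omega_f^{-1}$ on $\tilde M_f$ gives a representation $\omega_f^0$ of $M_fA_fN$. For a unitary representation $\kappa$ of $K_f$, restricted to $M_f$ and extended trivially to $A_fN$, put
\[
I_P(f,\kappa)=\Ind_{M_fA_fN}^P(\kappa\otimes\omega_f^0),\qquad
I_{MN}(f,\kappa)=\Ind_{M_fN}^{MN}(\kappa\otimes\omega_f^0).
\]
Write $I_{MN}(f,\kappa)^a$ for the conjugate by $a\in A$. The stabilizer of $\omega_f$ in $MA$ is $M_fA_f$. By Mackey's theorem these representations are therefore irreducible when $\kappa|_{M_f}$ is irreducible. They are then inequivalent for distinct data $f\in\mathcal F_S$, $\kappa|_{M_f}$ and, in the case of $MN$, $a\in A/A_f$.

\section{Restriction to $N$ of unitary representations of $G$}\label{S:N}

For a unitary representation $(\pi,\cH)$ of $G$ and an initial set $S$, let $\cH_S$ be the spectral subspace of $\pi|_N$ for the representations $\omega_f$ with $f$ of support $S$.

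\begin{proposition}\label{P:pure}
We have $\cH=\bigoplus_S\cH_S$, and each $\cH_S$ is $G$-invariant.
\end{proposition}

\begin{proof}
We use induction on $|\cB|$. Split off the vectors fixed by the normal subgroups $G(\beta)$, for $\beta$ a top root. If all these subgroups act trivially, then $\cH=\cH_\emptyset$. So we may assume that one of them, $G(\beta)$, has no nonzero fixed vector. Then $\pi|_Q$ is the sum of the spaces \eqref{Eq:Mackey}. By induction, each $\cH'$ is the sum of $\tilde G'$-invariant subspaces $\cH'_{S'}$. On $\Ind(\omega_\chi\otimes\cH'_{S'})$ the group $N$ acts through the $\omega_f$ of support $S'\cup\{\beta\}$. This proves the first assertion, and shows that each $\cH_S$ is $Q$-invariant.

It remains to prove invariance under $\exp\g_{-\alpha}$ for the simple roots $\alpha$ not orthogonal to $\beta$. It suffices to treat the spaces $\cH^\gamma=\bigoplus_{S\ni\gamma}\cH_S$. Since $\cH^\beta=\cH$, we may assume $\gamma\ne\beta$. Then $\alpha\notin\Pi_\gamma$.

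Choose $\alpha_0\in\Pi_\gamma$ with $\langle\alpha_0,\gamma\rangle>0$. Let $\lambda$ be a positive multiple of the fundamental weight of $\alpha_0$ which is the highest restricted weight of an irreducible finite-dimensional $\g$-module with one-dimensional $\lambda$-weight space. Such $\lambda$ exists by the Cartan--Helgason theorem \cite[Ch.~VIII]{Kn}. Let $v$ span that weight space, and let $v^*$ be the highest weight vector of the dual module, of weight $-w_0\lambda$. As $-w_0$ fixes $\gamma$, it permutes $\Pi_\gamma$. Hence $\fr n$ and $\g_{-\alpha}$ annihilate both $v$ and $v^*$.

Let $k$ be minimal with $\langle U_k(\g)v,v^*\rangle\ne0$, and put $q(R)=\langle R^kv,v^*\rangle$ for $R\in\g$. This is a nonzero polynomial, invariant under $\fr n$ and $\g_{-\alpha}$. By minimality, and since $\fr pv\subset\bbC v$, it factors through $\g/\fr p\cong\fr n^*$. Its symmetrization $z$ is thus a central element of $U(\fr n)$ which commutes with $\g_{-\alpha}$. It acts on $\omega_f$ by the scalar $q(\bi f)$ \cite[\S4.6]{CG}.

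Put $k_\delta=\lambda(H_\delta)$ for $\delta\in\cB$. Then $\lambda-w_0\lambda=\sum k_\delta\delta$, and $k_\delta\ne0$ exactly when $\delta\le\gamma$. Let $f$ correspond to $\sum_{\delta\in S}Y_\delta$. The $Y_\delta$ commute and their weights are linearly independent, so only the monomial $\prod Y_\delta^{k_\delta}$ can contribute to $q(f)$. Now $z$ acts nontrivially on $L^2(G)$, so the first assertion gives $q(f)\neq0$ for some $f$. Hence $k=\sum k_\delta$. By $\fr{sl}_2$-theory, $\prod Y_\delta^{k_\delta}v$ spans the lowest weight space whenever the $Y_\delta$ involved are nonzero. We conclude that $q(f)\ne0$ if and only if $\gamma\in S$.

Therefore $\cH^\gamma$ is the closure of the span of the spaces $\pi(z*\varphi)\cH$ with $\varphi\in C_c^\infty(N)$, that is, the closure of $z\cH^\infty$. This space is invariant under $\exp\g_{-\alpha}$.
\end{proof}

\begin{corollary}\label{C:pure}
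Let $\pi$ be irreducible. There is a unique initial set $S=S(\pi)$ with $\cH=\cH_S$. An initial set $S'$ is the support of a normalized $f$ with $\cH_f\ne0$ if and only if $S'\subset S$. Moreover
\begin{equation}\label{Eq:resP}
\pi|_P\cong\bigoplus_{f\in\mathcal F_S}\Ind_{M_fA_fN}^P(\omega_f\otimes\cH_f),
\end{equation}
and for $f\in\mathcal F_S$ the noncompact simple factors of $\tilde G_f$ act trivially on $\cH_f$.
\end{corollary}

\begin{proof}
The first claim is Proposition~\ref{P:pure}. The spectrum of $\pi|_{U_{S'}}$ is then carried by functionals of support $S\cap S'$. With \eqref{Eq:tower}, this gives the second claim. It also shows that $\pi|_{Q_S}$ is the sum of the spaces \eqref{Eq:tower} over $f\in\mathcal F_S$. Restricting to $P$ and using \eqref{Eq:QS}, we get \eqref{Eq:resP}.

By Proposition~\ref{P:pure} for $\tilde G_f$, the group $N\cap G_f$ acts on $\cH_f$ through representations $\omega_{f'}$. Since $\omega_f\otimes\omega_{f'}=\omega_{f+f'}$ and $\cH=\cH_S$, only $f'=0$ occurs. So $N\cap G_f$ acts trivially, and hence so do the noncompact simple factors.
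\end{proof}

\section{Obtaining the multiplicity space from $K$-types}\label{S:step}

\subsection{Statement and first estimates}\label{SS:statement}

We keep the notation of \S\ref{SS:top}, with $(\pi,\cH)$ an arbitrary unitary representation. Let $\cH^{\fr v}$ be the closure of the space of $K$-finite vectors annihilated by $\fr v$. Let $\cH^{\fr v}[n]$ be the part of it on which $h$ has eigenvalues in $[n,n+2)$. This is a representation of $K'$ which depends only on $\pi|_K$.

\begin{theorem}\label{T:step}
For each $\kappa\in\widehat{K'}$, the multiplicity $[\cH^{\fr v}[n]:\kappa]$ is a non-decreasing function of $n>0$, and
\[
\lim_{n\to\infty}[\cH^{\fr v}[n]:\kappa]=[\Omega\otimes\cH':\kappa].
\]
\end{theorem}

Fix $\kappa$. The center of the connected subgroup generated by the triple is central in $K'$. Hence the eigenvalues of $h$ on $\kappa$-isotypic vectors lie in one class modulo $2$, and from now on $n$ runs over this class.

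Let $C_G$ and $C_K$ be the Casimir operators defined by $B$, so that $C_K\ge0$. The operator $C_G$ is essentially self-adjoint, and its spectral subspaces are $G$-invariant \cite{NS}. Let $\mathcal D$ be the space of $K$-finite vectors lying in a bounded spectral subspace of $C_G$. These vectors are in the domain of all powers of the Laplacian $C_G-2C_K$, so they are smooth \cite{Ne}. The space $\mathcal D$ is stable under $\g$ and $K$, and its intersection with $\cH^{\fr v}[n]$ is dense in $\cH^{\fr v}[n]$. For a smooth vector with $hv=nv$,
\begin{equation}\label{Eq:sl2}
\|E_+v\|^2=\|E_-v\|^2+n\|v\|^2 .
\end{equation}
So $E_+$ is injective for $n>0$, which proves the monotonicity.

Let $p^{\fr v}$ be the orthogonal projection onto $\cH^{\fr v}$. Let $\{R_j\}$ be an orthonormal basis of $\fr v$ consisting of eigenvectors of $\ad h$.

\begin{lemma}\label{L:gap}
Let $v$ be a smooth $\kappa$-isotypic vector with $hv=nv$, where $n>0$.
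\begin{enumerate}
\item If $v\in\cH^{\fr v}$, then $\langle C_Kv,v\rangle=(\frac12n^2+O(n))\|v\|^2$.
\item For large $n$, we have $\sum_j\|R_jv\|^2\ge cn\|v-p^{\fr v}v\|^2$.
\end{enumerate}
The constant $c>0$ and the implied constant do not depend on $v$ or $n$.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\fr k(0)$, and a positive system of $\fr k_\bbC$ containing the roots of $\fr v$, with half sum $\rho_K$. Let $\beta^c=B(h,\cdot)$ be the weight of $E_+$, so that $|\beta^c|^2=2$. By Lemma~\ref{L:structure}(2), the $\fr k(0)$-types in question have highest weights $\nu=\nu'+\frac n2\beta^c$ with $\nu'$ in a fixed finite set. This gives (1).

On the $\fr k(0)$-type $\nu$ inside the $\fr k$-type $\mu$, the difference of the two Casimir operators gives
\[
2\sum_jR_j^*R_j=|\mu+\rho_K|^2-|\nu+\rho_K|^2\ge2\langle\mu-\nu,\nu+\rho_K\rangle .
\]
Outside $\cH^{\fr v}$, the weight $\mu-\nu$ is a sum of positive roots, at least one of them in $\fr v$. For large $n$, the weight $\nu+\rho_K$ is dominant, and its product with each root of $\fr v$ is at least $cn$. This gives (2).
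\end{proof}

Both halves of the proof of Theorem~\ref{T:step} involve a large parameter $t$. Put
\begin{gather*}
D_R=R-\bi t^2\chi(R)\quad(R\in\g_\bbC),\qquad a_t=\exp(-(\log t)H),\\
\rho_t(R)=e^{-\bi t\chi(R)}\pi(\exp(R/t))\quad(R\in\g).
\end{gather*}
Then $R\,\pi(a_t)=t^j\pi(a_t)R$ for $R\in\g_j$. Symbols $O$ and $o$ applied to vectors refer to the norm, as $t\to\infty$.

\subsection{From $Q$ to $K$}\label{SS:QtoK}

We prove that $[\Omega\otimes\cH':\kappa]\le\lim_n[\cH^{\fr v}[n]:\kappa]$.

Identify $\g_2^*$ with $\g_2$ by the inner product. Let $\varphi(\zeta)=\int_{\g_2}\hat\varphi(R)e^{\bi\zeta(R)}dR$ be a Schwartz function on $\g_2^*$, and let $u\in\cH^\infty$. Define the smooth vector
\[
\Phi_t(\varphi,u)=t^{d/2}\int_{\g_2}\hat\varphi(R)\,\rho_t(R)\pi(a_t)u\,dR
=t^{d/2}\,\pi(a_t)\,\varphi\bigl(t(\xi-\chi)\bigr)u ,
\]
where $\xi$ is the spectral variable of $\exp\g_2$.

\begin{lemma}\label{L:Phi}
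For $\varphi$ in a bounded set of Schwartz functions, $\Phi_t(\varphi,u)=O(1)$, and the estimates in \textup{(2)} and \textup{(4)} below are uniform.
\begin{enumerate}
\item $\langle\Phi_t(\varphi,u),\Phi_t(\varphi',u')\rangle\to\langle\varphi,\varphi'\rangle_{L^2}\langle\ev u,\ev u'\rangle$.
\item $R\,\Phi_t(\varphi,u)=O(1)$ for $R\in\g_{-1}+\g_{-2}$.
\item $W\Phi_t(\varphi,u)=t\,\Phi_t(\varphi,Wu)$ for $W\in\g_1$.
\item For $R\in\g_2$,
\[
D_R\Phi_t(\varphi,u)=\bi t\,\Phi_t(\zeta(R)\varphi,u),\qquad
(JR)\Phi_t(\varphi,u)=t\,\Phi_t(\partial_R\varphi,u)+O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The boundedness and (1) hold because the spectral measure of $(u,u')$ is finite and has a continuous density near $\chi$. For the rest, move an element $R\in\g_j$ past $\rho_t(R')\pi(a_t)$ in the integral. It becomes
\[
\sum_{k\geq0} t^{j+k}\,(-\ad R')^kR/k!,\qquad (\ad R')^kR\in\g_{j+2k}.
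\]
If $j<0$, the nonzero terms have $j+k\le0$, which gives (2). Part (3) and the first formula of (4) are immediate. For $b=JR$ the sum is $b+t[b,R']$, and $[b,R']$ acts by $\bi\xi([b,R'])$. Write $\xi=\chi+\zeta/t$ and use $\chi([JR,R'])=(R,R')$. This gives the second formula.
\end{proof}

The integral \eqref{Eq:vacuum}, taken in $\pi$, preserves $\cH^\infty$ and commutes with $K'$ and $\ev$. Also $\ev$ has dense image. Hence for each finite $k\le[\Omega\otimes\cH':\kappa]$ there is a $K'$-stable space $F\subset\cH^\infty$, isomorphic to $k$ copies of $\kappa$, which $\ev$ maps injectively into $\Omega\otimes\cH'$. It suffices to embed $F$ in $\cH^{\fr v}[n]$ for some $n>0$.

Let $\varphi_0=e^{-|\zeta|^2/2}$, and put $y_t=\Phi_t(\varphi_0,u)$ for $u\in F$. The map $u\mapsto y_t$ is $K'$-equivariant. We have $\partial_R\varphi_0=-\zeta(R)\varphi_0$, and $\ev(Wu)=0$ for $W\in\g_1^+$. So Lemmas~\ref{L:structure}(2) and \ref{L:Phi} give
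\begin{equation}\label{Eq:yt}
R_jy_t=o(t),\qquad Hy_t=O(t),\qquad Yy_t=O(1).
\end{equation}
Thus $y_t$ is nearly a highest weight vector. It is, however, spread over about $t$ eigenvalues of $h$, and we must isolate one of them.

Since $h-t^2=-\bi D_X+\bi Y$, Lemma~\ref{L:Phi} shows that the derivative in $s$ of
\[
e^{-\bi s(h-t^2)/t}\,\Phi_t(e^{\bi s\zeta(X)}\varphi_0,u)
\]
is $O(1/t)$ for bounded $s$. Comparing characteristic functions, we find that the spectral measure of $y_t$ for $(h-t^2)/t$ converges weakly to $\|\ev u\|^2\,g(s)\,ds$, where $g$ is a positive Gaussian.

Let $p_n$ be the projection onto the $n$-eigenspace of $h$. Put
\[
y'=(E_++\tfrac12h)y_t=(\tfrac12H+\bi Y)y_t,\qquad y''=(\tfrac12h-E_-)y_t=(-\tfrac12H+\bi Y)y_t .
\]
Both are $O(t)$ by \eqref{Eq:yt}. From $E_+^*=-E_-$ we get
\[
\tfrac{n+2}2\|p_{n+2}y_t\|^2-\tfrac n2\|p_ny_t\|^2
=\langle p_{n+2}y',p_{n+2}y_t\rangle-\langle p_ny_t,p_ny''\rangle .
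\]
By Cauchy--Schwarz, the sum over $n$ of the absolute values of the right side is $O(t)$.

For $s\in[0,1]$, let $n=n(s)$ be the member of our class modulo $2$ in $[t^2+ts,\,t^2+ts+2)$. Define Hermitian forms on $F$ by
\[
\Gamma_t(s)(u)=\frac n{2t}\|p_ny_t\|^2,\qquad
\Gamma_t^\perp(s)(u)=\frac n{2t}\|(1-p^{\fr v})p_ny_t\|^2 .
\]
We have just shown that $\Gamma_t$ has uniformly bounded variation in $s$. Each $n$ occupies an interval of length $2/t$, and $n/t^2\to1$. So $\Gamma_t(s)(u)$ converges weakly on $(0,1)$ to $g(s)\|\ev u\|^2$. By Helly's theorem it converges in $L^1(0,1)$. On the other hand, Lemma~\ref{L:gap}(2) and \eqref{Eq:yt} give
\[
\int_0^1\Gamma_t^\perp(s)(u)\,ds\le Ct^{-2}\sum_j\|R_jy_t\|^2\longrightarrow0 .
\]
As $F$ is finite-dimensional, $\Gamma_t(s)-\Gamma_t^\perp(s)$ is positive definite for some large $t$ and some $s$. Then $u\mapsto p^{\fr v}p_ny_t$ embeds $F$ in $\cH^{\fr v}[n]$, as required.

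\subsection{From $K$ to $Q$}\label{SS:KtoQ}

We now prove the opposite inequality. Let $n_0>0$, and let $F\subset\mathcal D\cap\cH^{\fr v}$ be a finite-dimensional $K'$-stable $\kappa$-isotypic space on which $h=n_0$. It suffices to embed $F$ in $\Omega\otimes\cH'$.

Let $t$ run over the positive integers. Call a bounded sequence $(w_t)$ of smooth vectors \emph{localized} if $D_Rw_t=O(t)$ for all $R\in\g$.

\begin{lemma}\label{L:packet}
There are $K'$-equivariant isometries $w_t\colon F\to\cH^\infty\cap\cH^{\fr v}$ such that, for each $x\in F$, the sequence $w_t(x)$ is localized and $D_{E_++h}\,w_t(x)=O(1)$.
\end{lemma}

\begin{proof}
For $n=n_k=n_0+2k$ put $F_n=E_+^kF\subset\cH^{\fr v}$. We first estimate $E_+$ on $F_n$. The operator $T=E_+^*E_+$ differs from $\frac14(h^2+2h)$ by a central element of $U(\fr{sl}_2)$. Hence for $x\in F$,
\[
TE_+^kx=E_+^k(T+c_k)x,\qquad c_k=\tfrac14(n_k^2+2n_k-n_0^2-2n_0)\ge0 .
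\]
It follows that $\|E_+^kx\|^2=\langle\prod_{j<k}(T+c_j)x,x\rangle$. All powers of $T$ are positive, so
\begin{equation}\label{Eq:lower}
\|E_+v\|^2\ge c_k\|v\|^2\qquad(v\in F_n).
\end{equation}

Let $\{P_i\}$ be an orthonormal basis of the orthogonal complement of $\fr s\cap\fr{sl}_2$ in $\fr s$. All the $F_n$ lie in one bounded spectral subspace of $C_G$. For a unit vector $v\in F_n$, Lemma~\ref{L:gap}(1) therefore gives
\[
\|E_+v\|^2+\|E_-v\|^2+\sum_i\|P_iv\|^2=\langle(C_K-C_G)v,v\rangle=\tfrac12n^2+O(n).
\]
By \eqref{Eq:sl2} and \eqref{Eq:lower}, we get $\|E_+v\|=\frac12n+O(1)$ and $\sum_i\|P_iv\|^2=O(n)$. Also $\langle(C_K-\frac12h^2)v,v\rangle=O(n)$. Hence
\begin{equation}\label{Eq:perp}
Rv=O(\sqrt n)\qquad\text{for every }R\in\g\text{ orthogonal to }\fr{sl}_2 .
\end{equation}

Define equivariant isometries $\iota_n\colon F\to F_n$ as follows. Let $\iota_{n_0}$ be the identity, and let $-E_+\iota_n=\iota_{n+2}T_n$ be the polar decomposition. Then $T_n=\frac12n+O(1)$. Put
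\[
w_t=b_t\sum_n g_t(n)\,\iota_n,\qquad g_t(n)=\exp\Bigl(-\frac{(n-t^2)^2}{4t^2}\Bigr),
\]
where $b_t>0$ is chosen so that $w_t$ is an isometry. Its values are smooth, since $g_t$ decreases rapidly.

Clearly $D_hw_t=(h-t^2)w_t=O(t)$. If $R$ is an eigenvector of $\ad h$ orthogonal to $\fr{sl}_2$, then $\chi(R)=0$ and the spaces $RF_n$ are mutually orthogonal. So $D_Rw_t=O(t)$ by \eqref{Eq:perp}. Next, $D_{E_++h}=E_++h-\frac12t^2$. Its value on $w_t$ has $n$-th term
\[
b_t\,\iota_n\bigl((n-\tfrac12t^2)\,g_t(n)-g_t(n-2)\,T_{n-2}\bigr),
\]
apart from an exponentially small first term. Write $n=t^2+ts$, so that $g_t(n-2)=g_t(n)e^{s/t-1/t^2}$. The terms of order $t^2$ and $t$ cancel, and the bracket is $O((1+|s|)^3e^{|s|})\,g_t(n)$. Hence $D_{E_++h}w_t=O(1)$, and so $D_{E_+}w_t=O(t)$. Finally $D_{E_-}=-D_{E_+}^*$, which gives
\[
\|D_{E_-}w_t(x)\|^2=\|D_{E_+}w_t(x)\|^2-\langle hw_t(x),w_t(x)\rangle=O(t^2).\qedhere
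\]
\end{proof}

Fix a free ultrafilter $\mathscr U$ on the positive integers. In the Hilbert space ultrapower of $\cH$, let $\mathcal K$ be the closure of the space of classes of localized sequences.

\begin{lemma}\label{L:Heis}
The operators $\rho_t(R)$ induce a strongly continuous family of unitary operators $\rho(R)$ on $\mathcal K$, with
\[
\rho(R)\rho(R')=e^{\bi\chi([R,R'])/2}\rho(R+R')\qquad(R,R'\in\g).
\]
The class $w$ of a localized sequence lies in the domain of each generator $d\rho(R)$, and $d\rho(R)w$ is the projection to $\mathcal K$ of the class of $t^{-1}D_Rw_t$.
\end{lemma}

\begin{proof}
Let $(w_t)$ be localized. Since $\rho_t(R)=\exp(D_R/t)$, we have
\begin{equation}\label{Eq:Lip}
\|\rho_t(R)w_t-w_t\|\le C|R| .
\end{equation}
Since $\Ad(\exp(R/t))=1+O(1/t)$, the sequence $\rho_t(R)w_t$ is again localized. Now
\[
\exp(R/t)\exp(R'/t)=\exp((R+R')/t)\exp(R_t/t^2),\qquad R_t\to\tfrac12[R,R'],
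\]
and $\pi(\exp(R_t/t^2))=e^{\bi\chi(R_t)}\rho_t(R_t/t)$. With \eqref{Eq:Lip}, this gives the relation and the continuity. For another localized sequence $(u_t)$, we have uniformly in $t$
\[
\langle\rho_t(sR)w_t-w_t,u_t\rangle=s\langle t^{-1}D_Rw_t,u_t\rangle+O(s^2).
\]
So the difference quotients of $\rho(sR)w$, which are bounded, converge weakly to the asserted vector.
\end{proof}

By the Stone--von Neumann theorem, $\mathcal K=\mathscr F\otimes\mathcal M$. Here $\rho(\fr w)$ acts irreducibly on the Fock space $\mathscr F$, and the commutative group $\rho(\fr z)$ acts on $\mathcal M$. The annihilation operators are the $d\rho(R+\bi JR)$ with $R\in\fr u$. Choose a standard basis $\ell_j$ of their span, and let $\{e_{\mathbf k}\}$ be the Hermite basis of $\mathscr F$, with vacuum $e_0$.

Let $0\ne x\in F$, and let $w=\sum e_{\mathbf k}\otimes w^{\mathbf k}\neq0$ be the class of $w_t(x)$. By Lemmas~\ref{L:structure}(2), \ref{L:packet} and \ref{L:Heis}, there are $z_j\in\fr z_\bbC$ with $d\rho(\ell_j)w=d\rho(z_j)w$. In components this reads
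\[
\sqrt{k_j+1}\;w^{\mathbf k+\mathbf 1_j}=d\rho(z_j)\,w^{\mathbf k}.
\]
If $w^0$ were zero, all components would vanish. So $w^0\ne0$.

We now apply the vacuum projection before taking the limit. Extend the inner product of $\fr w$ to a $K'$-invariant one on $\g$ with $\fr z\perp\fr w$. Let $\eta\in C_c^\infty(\g)$ be $K'$-invariant and equal to $1$ near $0$. Put
\[
y_t(x)=\int_\g\eta(R/\sqrt t)\,e^{-|R|^2/4}\,\rho_t(R)\,w_t(x)\,dR .
\]
This is $K'$-equivariant in $x$. By \eqref{Eq:Lip}, its class is $y=\int e^{-|R|^2/4}\rho(R)w\,dR$. The integral over $\fr w$ is a multiple of the projection onto $e_0$. The integral over $\fr z$ is a strictly positive function of commuting self-adjoint operators, so it is injective. Hence
\begin{equation}\label{Eq:y}
y=e_0\otimes v,\qquad v\ne0 .
\end{equation}
Moreover, for all $k$ and all $R_1,\dots,R_k\in\g$,
\begin{equation}\label{Eq:allorders}
D_{R_1}\cdots D_{R_k}y_t=O(t^k).
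\end{equation}
Indeed, put $j(R)=\ad R/(e^{\ad R}-1)$. Then
\[
t^{-1}D_{R_1}\rho_t(R)=\bigl(\partial_{j(R/t)R_1}+\bi t\chi(j(R/t)R_1-R_1)\bigr)\rho_t(R),
\]
where $\partial$ differentiates in $R$. For $|R|=O(\sqrt t)$, the coefficients and their derivatives are $O(1+|R|)$. So \eqref{Eq:allorders} follows by integration by parts.

\begin{lemma}\label{L:density}
Let $(y_t)$ satisfy \eqref{Eq:allorders}, and let $y$ be its class. The spectral measure of $y$ under $\rho(\g_2)$ has a continuous density near $0$. The sequence $t^{-d}\|\ev(\pi(a_t)^{-1}y_t)\|^2$ is bounded, and its limit along $\mathscr U$ is the value of this density at $0$.
\end{lemma}

\begin{proof}
Let $\nu_t$ be the spectral measure of $y_t$ under $\exp\g_2$, written in the variable $\zeta=(\xi-t^2\chi)/t$. Its density at $0$ is $t^{-d}\|\ev(\pi(a_t)^{-1}y_t)\|^2$. Its Fourier transform is $\langle\rho_t(R)y_t,y_t\rangle$, and its second moments are bounded. So $\nu_t$ converges weakly along $\mathscr U$ to the spectral measure of $y$.

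For $b\in\fr b$, the spectral measure of $\pi(\exp b)y_t$ is the translate of that of $y_t$ by $\exp b$. In the variable $\zeta$, the element $b/t$ acts by the vector field $b\cdot(\chi+\zeta/t)$. These fields converge to constant fields which span $\g_2^*$. Since $D_b=b$, it follows from \eqref{Eq:allorders} that all iterated derivatives of $\nu_t$ along these fields have bounded total variation. So on a fixed ball the densities of $\nu_t$ are bounded in every Sobolev space $W^{k,1}$. They are therefore precompact in the uniform norm, and the lemma follows.
\end{proof}

Put $v_t(x)=t^{-d/2}\ev(\pi(a_t)^{-1}y_t(x))\in\cH_\chi$. By \eqref{Eq:y}, the spectral measure of $y$ is a nonzero Gaussian. So Lemma~\ref{L:density} gives $\lim_{\mathscr U}\|v_t(x)\|>0$.

Let $W\in\g_1^+$. The sequence $t^{-1}Wy_t(x)$ also satisfies \eqref{Eq:allorders}, and its class is $d\rho(W)y=0$. We have $\pi(a_t)^{-1}W=tW\pi(a_t)^{-1}$, so Lemma~\ref{L:density} gives $\lim_{\mathscr U}\|Wv_t(x)\|=0$. The number operator of $\omega_\chi$ has a spectral gap above the vacuum. Hence the projection $v_t^0(x)$ of $v_t(x)$ to $\Omega\otimes\cH'$ satisfies $\lim_{\mathscr U}\|v_t^0(x)\|>0$.

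This holds for every $x\ne0$. So the bounded sequence of Hermitian forms $\|v_t^0(\cdot)\|^2$ on the finite-dimensional space $F$ has a positive definite limit. For some $t$, the $K'$-map $v_t^0\colon F\to\Omega\otimes\cH'$ is therefore injective. This completes the proof of Theorem~\ref{T:step}.\qed

\section{Branching laws for the restriction from $G$ to $P$ and $MN$}\label{S:laws}

\subsection{The general case}\label{SS:general}

Let $f=\chi_1+\dots+\chi_r$ be normalized, and put $h_j=-\bi(X_j-Y_j)$. Let $\fr v_f\subset\fr k_\bbC$ be the sum of the joint eigenspaces of $(h_1,\dots,h_r)$ whose eigenvalue is lexicographically positive. Define $\cH^{\fr v_f}$ as in \S\ref{SS:statement}. Let $\cH^{\fr v_f}[n_1,\dots,n_r]$ be the part on which each $h_j$ has eigenvalues in $[n_j,n_j+2)$. For $\kappa\in\widehat{K_f}$ put
\begin{equation}\label{Eq:mgeneral}
m_\pi(f,\kappa)=\lim_{n_r\to\infty}\cdots\lim_{n_1\to\infty}\bigl[\cH^{\fr v_f}[n_1,\dots,n_r]:\kappa\bigr].
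\end{equation}
This depends only on $\pi|_K$.

\begin{proposition}\label{P:iterate}
For every unitary representation $\pi$, the limit \eqref{Eq:mgeneral} exists and equals $[\Omega_f\otimes\cH_f:\kappa]$.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Take $\beta=\gamma_1$ in \S\ref{SS:top}, and let $f'=\chi_2+\dots+\chi_r$. By Lemma~\ref{L:structure}(2), we have $\fr v_f=\fr v\oplus\fr v_{f'}$ with $\fr v_{f'}\subset\fr k'_\bbC$. For a unitary representation $V$ of $K'$, the number $[V^{\fr v_{f'}}[n_2,\dots,n_r]:\kappa]$ is a combination, with fixed non-negative coefficients, of the $K'$-multiplicities of $V$. By Theorem~\ref{T:step} and monotone convergence, the limit over $n_1$ is
\[
\bigl[(\Omega\otimes\cH')^{\fr v_{f'}}[n_2,\dots,n_r]:\kappa\bigr].
\]
The character $\Omega$ is trivial on $\fr v_{f'}$ and shifts $n_2,\dots,n_r$ by constants. Now apply the induction hypothesis to the representation $\cH'$ of $\tilde G'$ and to $\kappa\otimes\Omega^{-1}$.
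\end{proof}

\begin{theorem}\label{T:main}
Let $\pi$ be an irreducible unitary representation of $G$. Then $S=S(\pi)$ is the largest initial set which supports some $f$ with $m_\pi(f,\cdot)\ne0$. For $f\in\mathcal F_S$, the $\kappa$ with $m_\pi(f,\kappa)\ne0$ have irreducible and pairwise inequivalent restrictions to $M_f$. Moreover:
\begin{enumerate}
\item There are unitary representations $\sigma_f$ of $M_fA_f$ such that
\[
\pi|_P\cong\bigoplus_{f\in\mathcal F_S}\Ind_{M_fA_fN}^P(\sigma_f\otimes\omega_f^0),\qquad
\sigma_f|_{M_f}\cong\bigoplus_\kappa m_\pi(f,\kappa)\,\kappa|_{M_f}.
\]
\item $\displaystyle\pi|_{MN}\cong\bigoplus_{f\in\mathcal F_S}\bigoplus_\kappa m_\pi(f,\kappa)\int^\oplus_{A/A_f}I_{MN}(f,\kappa)^a\,da$.
\item If $w_0=-1$ on $\fr a$, then $\displaystyle\pi|_P\cong\bigoplus_{f\in\mathcal F_S}\bigoplus_\kappa m_\pi(f,\kappa)\,I_P(f,\kappa)$.
\end{enumerate}
\end{theorem}

\begin{proof}
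The description of $S$ follows from Corollary~\ref{C:pure} and Proposition~\ref{P:iterate}. Let $f\in\mathcal F_S$. The group $K_f$ is generated by $M_f$ and the maximal compact subgroups of the noncompact simple factors of $G_f$. By Corollary~\ref{C:pure}, the latter act on $\Omega_f\otimes\cH_f$ through the scalar character $\Omega_f$. This proves the claim about restrictions to $M_f$.

Put $\sigma_f=\Omega_f\otimes\cH_f$, with $A_f$ acting on the second factor only. Then $\omega_f\otimes\cH_f=\sigma_f\otimes\omega_f^0$, so (1) follows from \eqref{Eq:resP} and Proposition~\ref{P:iterate}. Part (2) follows from (1) by Mackey's subgroup theorem, since $MN$ is normal in $P$ and $P/MA_fN=A/A_f$.

If $w_0=-1$, the $H_\gamma$ with $\gamma\in\cB$ span $\fr a$. So $\fr a_f$ is spanned by the $H_\gamma$ with $\gamma\notin S$. Each of these lies in the noncompact simple subgroup $G(\gamma)$ of $G_f$, which acts trivially on $\cH_f$. Hence $A_f$ acts trivially in $\sigma_f$, and (3) follows.
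\end{proof}

\begin{corollary}
Let $\pi_1$ and $\pi_2$ be irreducible unitary representations with $\pi_1|_K\cong\pi_2|_K$. Then $\pi_1|_{MN}\cong\pi_2|_{MN}$. If $w_0=-1$, then also $\pi_1|_P\cong\pi_2|_P$.
\end{corollary}

This answers Question~\ref{Q:main}. For example, when $w_0=-1$ the restriction to $P$ is constant along any family of irreducible complementary series.

\subsection{Connected groups}\label{SS:connected}

Suppose that $G$ is connected. Let $T_f\subset K$ be the torus generated by the $X_j-Y_j$. Its centralizer $K_0$ in $K$ is connected, so $K_0=K_fT_f$ by Lemma~\ref{L:structure}(2) and induction. Choose a maximal torus of $K$ containing $T_f$, and a positive system containing the roots of $\fr v_f$. Let $\gamma_j^c$ be the weight of the element $E_+$ of the $j$-th triple.

The $\gamma_j^c$ are characters of $K_0$, and they generate the group of characters trivial on $K_f$. Hence each $\kappa\in\widehat{K_f}$ extends to $K_0$, and the highest weight $\mu$ of the extension is unique modulo $\sum\bbZ\gamma_j^c$. The $\fr v_f$-invariants in $V_\mu$ form the irreducible $K_0$-module of highest weight $\mu$. So \eqref{Eq:mgeneral} coincides with \eqref{Eq:limit}, where a term with non-dominant weight is zero. Theorem~\ref{T:intro} now follows from Theorem~\ref{T:main} and \S\ref{SS:repP}.

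\begin{corollary}
Let $G$ be connected and $\pi$ irreducible and unitary. If $\pi|_K$ is multiplicity-free, then $\pi|_P$ is a multiplicity-free direct sum of irreducible representations.
\end{corollary}

\begin{proof}
By \eqref{Eq:limit} and Theorem~\ref{T:main}, each $\sigma_f|_{M_f}$ is multiplicity-free. So $\sigma_f$ is a multiplicity-free direct sum. Apply Theorem~\ref{T:main}(1) and Mackey's theorem.
\end{proof}

\subsection{Examples}\label{SS:examples}

If $G$ is simple of real rank one and $\pi$ is nontrivial, then $S=\{\beta\}$ and $K_f=M_f$. The multiplicity of $I_P(f,\kappa)$ in $\pi|_P$ is the limit of $[\pi|_K:V_{\mu+k\beta^c}]$.

\smallskip
{\it The group $\Spin(2n,1)$.} Here $M_f=\Spin(2n-2)$. In the coordinates of \cite{LOY}, take $f=\xi_0$. Then $h$ has the value $-2c_n$ on the weight $(c_1,\dots,c_n)$, and
\[
m_\pi\bigl(f,(b_1,\dots,b_{n-1})\bigr)=\lim_{k\to\infty}\bigl[\pi|_K:V_{(k,b_1,\dots,b_{n-2},-b_{n-1})}\bigr],
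\]
where $k\equiv b_1$ modulo $\bbZ$. The discrete series $\pi^+(\gamma)$ of \cite{LOY} has the $K$-types with $c_1\ge a_1+1\ge c_2\ge\dots\ge c_n\ge a_n+1$. Its constituents are thus given by
\[
a_1+1\ge b_1\ge a_2+1\ge\dots\ge a_{n-1}+1\ge-b_{n-1}\ge a_n+1 .
\]
This agrees with \cite[\S3.4]{LOY}, including the sign of $b_{n-1}$, which is found there by computing a Fourier transform.

\smallskip
{\it Other groups of real rank one.} For $\U(n,1)$ there are two functionals, both with $M_f=\U(n-1)\times\U(1)$. The multiplicities attached to $\kappa=(b;c)$ are the limits of the multiplicities of the $K$-types $(k,b;c-k)$ and $(b,-k;c+k)$, respectively. For $\Sp(n,1)$ we have $M_f=\Sp(n-1)\times\U(1)$, and the $K$-types to use are $(k+c,b;k)$. For $F_{4(-20)}$ we have $K=\Spin(9)$, $M_f=\SU(4)$ and $\beta^c=(\frac12,\frac12,\frac12,\frac12)$.

\smallskip
{\it The group $\Sp(2n,\bbR)$.} The initial sets are $\{2e_1,\dots,2e_r\}$, and $f$ is given by signs $\epsilon_1,\dots,\epsilon_r$. Here $K_f=\{\pm1\}^r\times\U(n-r)$, so $\kappa$ consists of $r$ parities and a highest weight $b$. The number $m_\pi(f,\kappa)$ is the limit of the multiplicity of the $K$-type with extreme weight $(\epsilon_1k_1,\dots,\epsilon_rk_r,b)$. The $k_j$ have the given parities and tend to infinity one after another, beginning with $k_1$.

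\begin{remark}\label{R:SL3}
The hypothesis $w_0=-1$ cannot be dropped from Theorem~\ref{T:main}(3). Let $\pi_s$, for $s\in\bbR$, be the spherical unitary degenerate principal series of $\SL_3(\bbR)$ on $L^2(\mathbb P^2(\bbR))$. These representations are irreducible, and their $K$-types are the even spherical harmonics, each occurring once. So $\sigma_f$ is one-dimensional. Restricting functions to the open $P$-orbit shows that $\pi_s|_P$ is the twist of $\pi_0|_P$ by $|p_{33}|^{\bi s}$. For $s\neq0$ this character is nontrivial on $A_f=\{\operatorname{diag}(a,a^{-2},a):a>0\}$. Hence the $\pi_s|_P$ are pairwise inequivalent, although the $\pi_s|_K$ are all equivalent.
\end{remark}

\end{document}
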